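# A stochastic Bihari–LaSalle inequality for square-root diffusions, and pathwise uniqueness in higher dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Stochastic Gronwall inequalities give uniqueness for SDEs with one-sided Lipschitz coefficients, including path-dependent ones. We prove an inequality of this kind which remains valid when the noise vanishes like a square root at a boundary. It holds in $L^p$ for $p\in(0,1)$ and fails for $p=1$.

As a consequence, multidimensional square-root diffusions with Lipschitz interaction are pathwise unique, with no lower bound on the drift at the boundary. This settles Swart's equation on the ball for every drift parameter, and the super-Markov chain equation of Athreya, Barlow, Bass and Perkins with locally Lipschitz coefficients. It also gives strong solutions of the $n\times n$ Wishart equation for all $\delta\ge n-1$, provided the initial value has rank at least $n-1$.

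**MSC2020 subject classifications:** 60H10, 60G44, 60J60, 34K50

## 1 Introduction

This article extends stochastic Gronwall inequalities to processes whose noise degenerates like a square root. The goal is a multidimensional uniqueness theorem which contains the standard models of this type.

**Earlier work on stochastic Gronwall inequalities:** These inequalities originate in the work of von Renesse and Scheutzow [17] on existence and uniqueness for SDEs with memory. They were developed further in [19], [23] and [16]. Geiss [10] obtained the sharp constants and nonlinear versions of Bihari–LaSalle type. For example, let $X\ge0$ satisfy $X_t\le\int_0^tX_s^*\,ds+M_t+H_t$, where $X^*$ is the running supremum, $M$ is a local martingale starting in $0$, and $H\ge 0$ is predictable and non-decreasing. Then [10, Corollary 5.2] gives
$$
\|X_T^*\|_p\le (1-p)^{-1/p}p^{-1}e^{T/(1-p)}\|H_T\|_p,\qquad p\in(0,1).
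$$
To deduce uniqueness, one applies this to the squared distance of two solutions. That step requires a one-sided Lipschitz condition.

**Earlier work on square-root diffusions:** Many models of population genetics and finance violate this condition. The theorem of Yamada and Watanabe [24] allows square roots if the $i$-th noise coefficient depends only on the $i$-th coordinate. For general systems, Hölder continuity is not enough [22]. Three equations have served as test cases for what lies in between.

The first is the equation on the closed unit ball of $\mathbb R^d$,
$$
dX=-cX\,dt+\sqrt{2(1-|X|^2)}\,dW,\qquad c\ge0. \tag{1.1}
$$
Swart [21] proved pathwise uniqueness for $c=0$ and for $c\ge1$. DeBlassie [8] reached $c>2(\sqrt2-1)$ and treated other smooth domains. Larsson and Pulido [13] added tangential noise. For $c>0$, all of these results need a sufficiently strong inward drift.

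The second is the super-Markov chain on $[0,\infty)^d$,
$$
dX^i=b_i(X)\,dt+\sqrt{2g_i(X)X^i}\,dW^i,\qquad i=1,\dots,d. \tag{1.2}
$$
Uniqueness in law is due to Athreya, Barlow, Bass and Perkins [1] and to Bass and Perkins [2]. Pathwise uniqueness was left open there even for smooth positive $g_i$. See He [12] for related results under conditions on the drift.

The third is the Wishart equation on positive semidefinite $n\times n$ matrices,
$$
dX=\delta I\,dt+\sqrt X\,dW+dW^{\top}\sqrt X. \tag{1.3}
$$
It has a weak solution for $\delta\ge n-1$, see [4], [6]. Strong solutions are known for $\delta\ge n+1$ and positive definite $X_0$, in which case the boundary is never reached [4], [15]. Graczyk and Małecki [11] proved uniqueness results for the eigenvalues and eigenvectors.

**Results of this article:** The main results are a stochastic Bihari–LaSalle inequality (Theorem 3.1) and a uniqueness theorem for path-dependent SDEs (Theorem 3.2). For the three test cases they give the following.

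**Theorem 1.1.** *Pathwise uniqueness holds*

a) *for (1.1), for every $c\ge0$;*

b) *for (1.2), whenever the $b_i$ are locally Lipschitz and the $g_i$ are positive and locally Lipschitz;*

c) *for (1.3), whenever $\delta\ge n-1$ and $X_0$ has rank at least $n-1$.*

To our knowledge, all three statements were open. We do not settle (1.3) for initial values of rank at most $n-2$.

**Why a stochastic Gronwall inequality is needed:** Let $X,\bar X$ solve (1.1), and put $Y=1-|X|^2$ and $\bar Y=1-|\bar X|^2$. The term that obstructs the usual argument is $\int(\sqrt Y-\sqrt{\bar Y})^2dt$. Up to harmless terms, it is a multiple of the quadratic variation of $Y-\bar Y$.

We therefore do not estimate this term pointwise. We show that a regularization of $|Y-\bar Y|$ is bounded by a local martingale plus a small increasing process. As the regularization is non-negative, this controls the quadratic variation of the local martingale, but only in $L^p$ with $p<1$. The restriction is real: first moments of the distance of two solutions are in general not Lipschitz in the initial value (Theorem 3.3).

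Several ingredients come from earlier work. Regularizing the absolute value is the idea of [24], and working with the boundary coordinate $Y$ follows [21] and [8]. The $L^p$ bound for martingales bounded from below goes back to Burkholder [5] and Lenglart [14], and we use it in the form given in [10]. The new steps are to regularize on a scale proportional to $Y+\bar Y$, and to feed the resulting quadratic variation back into the Gronwall argument.

## 2 Notation, assumptions and overview

The filtration satisfies the usual conditions. By $W$ we denote a finite or countable family of independent Brownian motions. Coefficients of $dW$ are measured in the $\ell^2$ or Hilbert–Schmidt norm. We write $Z_t^*=\sup_{s\le t}|Z_s|$.

### 2.1 Assumptions

A *modulus* is a non-decreasing function $\omega:[0,\infty)\to[0,\infty)$ such that $\omega(0)=0$, $\omega(r)\ge r$, and $\omega(r)/r$ is non-increasing. The main example is $\omega(r)=r$.

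**Definition 2.1 (Assumption $\mathcal A_{\rm root}$).** Fix $p\in(0,1)$, $K\ge1$, $T>0$, a modulus $\omega$ and a finite or countable set $I$. For each $i\in I$ consider continuous adapted processes on $[0,T]$ with
$$
\begin{aligned}
dZ^i&=f^i\,dt+g^i\,dW,\\
dY^i&=\beta^i\,dt+(Y^i)^{\theta_i}\gamma^i\cdot dW,\\
d\bar Y^i&=\bar\beta^i\,dt+(\bar Y^i)^{\theta_i}\bar\gamma^i\cdot dW.
\end{aligned}
$$
We require that

- $Z^i$ takes values in a Euclidean space, $Y^i$ and $\bar Y^i$ take values in $[0,K]$, and $\theta_i\in[\frac12,1]$;
- $f^i,g^i,\beta^i,\bar\beta^i,\gamma^i,\bar\gamma^i$ are progressively measurable and bounded by $K$;
- $|Y^i-\bar Y^i|\le K|Z^i|$.

Put $\pi^i=|\gamma^i|\,\big|(Y^i)^{\theta_i}-(\bar Y^i)^{\theta_i}\big|$. Assumption $\mathcal A_{\rm root}$ holds if, $dt\otimes\mathbb P$-almost everywhere,
$$
|f^i|+|g^i|+|\beta^i-\bar\beta^i|+|\gamma^i-\bar\gamma^i|\ \le\ \rho^i:=H^i+\sum_{j\in I}k_{ij}\big(\omega(Z^{j,*})+\pi^j\big). \tag{2.1}
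$$
Here $H^i\ge0$ is progressively measurable, and the constants $k_{ij}\ge0$ satisfy $k_{ii}\ge1$ and $\sum_jk_{ij}^p\le K$.

In applications, $Z^i$ is the difference of two solutions, and $Y^i,\bar Y^i$ measure their distances to a face of the boundary. The essential feature is the presence of the terms $\pi^j$, which can be as large as $|Z^j|^{1/2}$.

Now let $E\subset\mathbb R^d$ be a Borel set, and consider continuous $E$-valued solutions of
$$
dX_t=b(t,X)\,dt+\sigma(t,X)\,dW_t, \tag{2.2}
$$
where $b$ and $\sigma$ are measurable non-anticipative functionals of the path. We write $C^{2,1}$ for functions with locally Lipschitz second derivatives.

**Definition 2.2 (Assumption $\mathcal A_{\rm SDE}$).** Every point of $E$ has an open neighbourhood $U\subset\mathbb R^d$ which carries

- functions $h_1,\dots,h_m\in C^{2,1}(U)$ that are non-negative on $E\cap U$,
- exponents $\theta_1,\dots,\theta_m\in[\frac12,1]$,
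- measurable non-anticipative functionals $\gamma_1,\dots,\gamma_m$,

with the following property. For each $N$ there is an $L$ such that, for all $t\le N$ and all continuous $E$-valued paths $x,\bar x$ with $x_t^*,\bar x_t^*\le N$ and $x_t,\bar x_t\in U$,
$$
\sigma(t,x)^{\top}\nabla h_i(x_t)=h_i(x_t)^{\theta_i}\gamma_i(t,x),\qquad i=1,\dots,m, \tag{2.3}
$$
and each $F\in\{b,\sigma,\gamma_1,\dots,\gamma_m\}$ satisfies $|F(t,x)|\le L$ and
$$
|F(t,x)-F(t,\bar x)|\le L\Big(\omega\big((x-\bar x)_t^*\big)+\sum_{i=1}^m|\gamma_i(t,x)|\,\big|h_i(x_t)^{\theta_i}-h_i(\bar x_t)^{\theta_i}\big|\Big). \tag{2.4}
$$

There is no condition on the size or the sign of the drift at the boundary.

### 2.2 Notation and constants

For a random variable $\xi$ and a process $\varphi$ we put
$$
\|\xi\|_p=\mathbb E[|\xi|^p]^{1/p},\qquad [\varphi]_t=\Big(\int_0^t|\varphi_s|^2ds\Big)^{1/2}.
$$
For a modulus $\omega$ we define
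$$
G(r)=\int_1^r\frac{v\,dv}{\omega(v)^2},\qquad r>0.
$$
This function is strictly increasing and $G(\infty)=\infty$. In Sections 3 and 4, $C$ denotes a constant which depends only on $p,K,T$ and may change from line to line.

### 2.3 Overview of the results

| Equation | Earlier results | Pathwise uniqueness proved here |
|---|---|---|
| Ball, smooth domains | Pathwise uniqueness for strong inward drift [21], [8], [13] | Every Lipschitz drift (Corollary 6.1) |
| Super-Markov chains | Uniqueness in law [1], [2], [3] | Lipschitz coefficients, also for countably many sites (Corollary 6.2) |
| Wright–Fisher diffusions, catalytic networks | Uniqueness in law [9], [7] | Examples 6.3 and 6.4 |
| Wishart processes | Strong solutions for $\delta\ge n+1$, $X_0$ invertible [4], [15] | $\delta\ge n-1$, rank $X_0\ge n-1$ (Corollary 6.6) |

## 3 Main results

### 3.1 A stochastic Bihari–LaSalle inequality with square-root terms

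**Theorem 3.1.** *Assume $\mathcal A_{\rm root}$. Let $a>0$ satisfy $\|Z_0^i\|_p+\|[H^i]_T\|_p\le a$ for all $i\in I$. Then, for all $t\in[0,T]$,*
$$
\sup_{i\in I}\Big(\|Z_t^{i,*}\|_p+\|[\pi^i]_t\|_p\Big)\le C\,G^{-1}\big(G(Ca)+Ct\big). \tag{3.1}
$$
*For $\omega(r)=r$, the left-hand side is therefore at most $Ca$. If $G(0+)=-\infty$ and all $Z_0^i$ and $H^i$ vanish, then all $Z^i$ vanish.*

### 3.2 Pathwise uniqueness

**Theorem 3.2.** *Assume $\mathcal A_{\rm SDE}$ with a modulus that satisfies*
$$
\int_{0+}\frac{r\,dr}{\omega(r)^2}=\infty. \tag{3.2}
$$
*Then any two solutions of (2.2) with the same Brownian motion and the same initial value are indistinguishable.*

By the Yamada–Watanabe theorem [18, Chapter IX], the existence of a weak solution then implies the existence of a unique strong solution.

### 3.3 Sharpness

Condition (3.2) cannot be weakened, even without a boundary. If it fails, then $dX=\omega(|X|)\,dW$ has several solutions from the origin in dimension $d\ge3$ [22]. Two other features of the results are also necessary.

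**Theorem 3.3.**

a) *The linear case of Theorem 3.1 is false for $p=1$, even if the running supremum on the left of (3.1) is replaced by the value at time $t$.*

b) *Theorem 3.2 is false if the factor $|\gamma_i(t,x)|$ is removed from (2.4). Indeed, the equation*
$$
dY=|U|\,dt,\qquad dU=\sqrt Y\,dW \tag{3.3}
$$
*on $[0,\infty)\times\mathbb R$ has a non-zero solution starting at the origin.*

Thus a square root may drive the motion along the boundary only because it also drives the motion normal to it.

## 4 Proofs of the results of Section 3

### 4.1 Local martingales that are bounded from below

We use the Burkholder–Davis–Gundy (BDG) inequalities, which hold for continuous local martingales and all $p>0$ [18, Chapter IV]. We also use the following case of Lenglart's inequality [10, Theorem 3.9 a)]. Let $M$ be a continuous local martingale with $M_0=0$, and let $J\ge0$ be continuous, adapted and non-decreasing. If $J+M\ge0$, then
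$$
\|(J+M)_t^*\|_p\le(1-p)^{-1/p}p^{-1}\|J_t\|_p,\qquad p\in(0,1).
$$

**Lemma 4.1.** *In this situation, $\|\langle M\rangle_t^{1/2}\|_p\le C\|J_t\|_p$.*

*Proof.* We have $M_t^*\le(J+M)_t^*+J_t$. Apply the inequality above, and then BDG. ∎

### 4.2 Main lemma: regularization on a cone

In this subsection we consider a single pair $Y,\bar Y$ as in Definition 2.1 and drop the index $i$. Put $D=Y-\bar Y$ and $V=Y+\bar Y$, so that $|D|\le V\le2K$. We use the convention $0/0=0$. Since $\theta\in[\frac12,1]$,
$$
Y^\theta+\bar Y^\theta\le C\sqrt V,\qquad |Y^\theta-\bar Y^\theta|\le C\big|\sqrt Y-\sqrt{\bar Y}\big|\le C\frac{|D|}{\sqrt V}. \tag{4.1}
$$

**Lemma 4.2.** *Let $\rho\ge|\beta-\bar\beta|+|\gamma-\bar\gamma|$ be progressively measurable with $[\rho]_T<\infty$. Let $\varepsilon$ be a strictly positive, continuous, adapted, non-decreasing process. Then there is a progressively measurable $\mu$ with $[\mu]_T<\infty$ such that*
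$$
0\le|D_0|+C\int_0^t\Big(\varepsilon_s+\frac{\rho_s^2}{\varepsilon_s}\Big)ds+\int_0^t\mu_s\cdot dW_s\qquad\text{for all }t\le T, \tag{4.2}
$$
*and*
$$
\pi\le C\big(|\mu|+\varepsilon+\sqrt V\rho\big). \tag{4.3}
$$

*Proof.* The noise coefficients of $D$ and $V$ are $\xi=Y^\theta\gamma-\bar Y^\theta\bar\gamma$ and $\zeta=Y^\theta\gamma+\bar Y^\theta\bar\gamma$. Write
$$
\xi=(Y^\theta-\bar Y^\theta)\gamma+\bar Y^\theta(\gamma-\bar\gamma). \tag{4.4}
$$
By (4.1),
$$
|\xi|\le C\Big(\frac{|D|}{\sqrt V}+\sqrt V\rho\Big),\qquad|\zeta|\le C\sqrt V. \tag{4.5}
$$

**Step 1: The regularization.** For $x\in\mathbb R$ and $v,\varepsilon>0$ define
$$
\phi=\sqrt{x^2+\varepsilon^2v^2},\qquad\Psi(x,v,\varepsilon)=\phi-\varepsilon v.
$$
The function $\Psi$ is smooth and satisfies $0\le\Psi\le|x|$. Its first derivatives are
$$
\Psi_x=\frac x\phi,\qquad\Psi_v=\varepsilon\Big(\frac{\varepsilon v}\phi-1\Big)\in[-\varepsilon,0],\qquad\Psi_\varepsilon=v\Big(\frac{\varepsilon v}\phi-1\Big)\le0.
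$$
Its second derivatives in $(x,v)$ are
$$
\Psi_{xx}=\frac{\varepsilon^2v^2}{\phi^3},\qquad\Psi_{xv}=-\frac{\varepsilon^2xv}{\phi^3},\qquad\Psi_{vv}=\frac{\varepsilon^2x^2}{\phi^3}.
$$

Fix $\kappa>0$, put $V_\kappa=V+\kappa$, and apply Itô's formula to $\Psi(D,V_\kappa,\varepsilon)$. The term with $d\varepsilon$ is non-positive. The first-order drift is at most
$$
|\beta-\bar\beta|+\varepsilon|\beta+\bar\beta|\le\rho+2K\varepsilon\le C\Big(\varepsilon+\frac{\rho^2}\varepsilon\Big).
$$
By (4.5), the second-order term satisfies
$$
\frac{\varepsilon^2}{2\phi^3}\,|V_\kappa\xi-D\zeta|^2\le C\Big(\frac{\varepsilon^2V_\kappa^2D^2}{\phi^3V}+\frac{\varepsilon^2V_\kappa^2V\rho^2}{\phi^3}+\frac{\varepsilon^2D^2V}{\phi^3}\Big). \tag{4.6}
$$
We have $|D|\le\phi$ and $\varepsilon V\le\varepsilon V_\kappa\le\phi$. Hence the second summand in (4.6) is at most $\rho^2/\varepsilon$, and the third is at most $\varepsilon$.

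The first summand vanishes on $\{V=0\}$. On $\{V>0\}$ it is bounded both by $|D|/V\le1$ and by $\varepsilon V_\kappa/V$. It is therefore at most $\varepsilon+o_\kappa$, where
$$
o_\kappa=\min\{1,\varepsilon\kappa/V\}\,\mathbf 1_{\{V>0\}}.
$$
Since $\Psi\ge0$, and since its initial value is at most $|D_0|$, we obtain
$$
0\le|D_0|+C\int_0^t\Big(\varepsilon+\frac{\rho^2}\varepsilon+o_\kappa\Big)ds+\int_0^t\mu_\kappa\cdot dW,\qquad\mu_\kappa=\Psi_x\xi+\Psi_v\zeta.
$$

**Step 2: The limit $\kappa\to0$.** By dominated convergence, $\int_0^To_\kappa\,ds\to0$. Moreover $|\mu_\kappa|\le|\xi|+\varepsilon|\zeta|$, and $\mu_\kappa$ converges pointwise to a process $\mu$. On $\{V=0\}$ we have $\mu=0$, because $\xi=\zeta=0$ there. On $\{V>0\}$,
$$
\mu=\frac{D}{\sqrt{D^2+\varepsilon^2V^2}}\,\xi+\Psi_v(D,V,\varepsilon)\,\zeta. \tag{4.7}
$$
The stochastic integrals therefore converge uniformly in probability. This proves (4.2).

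**Step 3: Proof of (4.3).** On $\{|D|\le\varepsilon V\}$, (4.1) gives $\pi\le C\varepsilon\sqrt V\le C\varepsilon$.

On $\{|D|>\varepsilon V\}$, the coefficient of $\xi$ in (4.7) has absolute value at least $1/\sqrt2$. Hence $|\xi|\le\sqrt2\,(|\mu|+\varepsilon|\zeta|)\le C(|\mu|+\varepsilon)$. By (4.4) and (4.1), $\pi\le|\xi|+C\sqrt V\rho$. ∎

### 4.3 Proof of the Bihari–LaSalle inequality

*Proof of Theorem 3.1.* Define
$$
R_t^i=a+|Z_0^i|+[\rho^i]_t,\qquad u(t)=\sup_{i\in I}\|R_t^i\|_p.
$$
Since $p<1$, all non-negative random variables $\xi_j$ satisfy
$$
\Big\|\sum_jk_{ij}\xi_j\Big\|_p^p\le K\sup_j\|\xi_j\|_p^p. \tag{4.8}
$$
The processes $f^i,g^i,\pi^i$ are uniformly bounded, and $\omega(r)\le\omega(1)(1+r)$. Together with (4.8), this shows that $u(T)<\infty$.

By (2.1), the Cauchy–Schwarz inequality and BDG, and because $k_{ii}\ge1$,
$$
\|Z_t^{i,*}\|_p\le Cu(t),\qquad[\pi^i]_t\le R_t^i,\qquad[\omega(Z^{i,*})]_t\le R_t^i. \tag{4.9}
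$$
It therefore suffices to bound $u$.

**Step 1: An estimate for $\pi^i$.** Let $A\ge1$ be a parameter. No constant in this step depends on $A$. We apply Lemma 4.2 to the $i$-th pair with $\rho=\rho^i$ and $\varepsilon=AR^i$, and call the resulting integrand $\mu^i$. We have
$$
\int_0^t\varepsilon_s\,ds\le A\sqrt T\,[R^i]_t,\qquad
\int_0^t\frac{(\rho_s^i)^2}{\varepsilon_s}\,ds\le\frac1A\int_0^t\frac{(\rho_s^i)^2}{[\rho^i]_s}\,ds=\frac2A[\rho^i]_t\le\frac2AR_t^i.
$$
Also $|Y_0^i-\bar Y_0^i|\le K|Z_0^i|$. So (4.2) and Lemma 4.1 give
$$
\|[\mu^i]_t\|_p\le C\big(a+A^{-1}u(t)+A\|[R^i]_t\|_p\big). \tag{4.10}
$$

On $\{Y^i+\bar Y^i\le A^{-2}\}$ we bound $\pi^i$ by (4.3). On the complement, (4.1) gives $\pi^i\le CA|Z^i|\le CA\,\omega(Z^{i,*})$. In both cases
$$
\pi^i\le C\big(|\mu^i|+AR^i+A^{-1}\rho^i+A\,\omega(Z^{i,*})\big).
$$
Set
$$
w(t)=\sup_{j\in I}\big\|[R^j]_t+[\omega(Z^{j,*})]_t\big\|_p.
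$$
With (4.10) we obtain
$$
\|[\pi^i]_t\|_p\le C\big(a+A^{-1}u(t)+Aw(t)\big). \tag{4.11}
$$

**Step 2: Absorption.** By the definition of $\rho^i$ and Minkowski's inequality in time,
$$
R_t^i\le a+|Z_0^i|+[H^i]_t+\sum_jk_{ij}\big([\omega(Z^{j,*})]_t+[\pi^j]_t\big).
$$
By (4.8) and (4.11),
$$
u(t)\le C\big(a+A^{-1}u(t)+Aw(t)\big).
$$
We now fix $A$ so large that $C/A\le\frac12$. As $u(t)$ is finite, it follows that
$$
u(t)\le C\big(a+w(t)\big). \tag{4.12}
$$

**Step 3: Iteration.** Let $0\le s\le t\le T$. By monotonicity and (4.9),
$$
[R^j]_t\le\sqrt T\,R_s^j+\sqrt{t-s}\,R_t^j,\qquad[\omega(Z^{j,*})]_t\le R_s^j+\sqrt{t-s}\,\omega(Z_t^{j,*}).
$$
For $z\ge0$ and $r>0$ we have $\omega(z)\le\frac{\omega(r)}r(z+r)$ and $\frac{\omega(r)}r\ge1$. Moreover $a\le u(s)$. Hence (4.12) and (4.9) give a constant $C_1=C_1(p,K,T)\ge1$ such that
$$
u(t)\le C_1\Big(u(s)+\sqrt{t-s}\,\frac{\omega(r)}r\big(u(t)+r\big)\Big)\qquad\text{for all }r>0.
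$$
Put $\Lambda=2C_1+1$ and $\ell(r)=r^2/(4C_1^2\omega(r)^2)$. We have shown that
$$
u(s)\le r\ \text{ and }\ t-s\le\ell(r)\qquad\text{imply}\qquad u(t)\le\Lambda r. \tag{4.13}
$$

The function $\ell$ is non-decreasing. With $C_2=4C_1^2\log\Lambda$, it follows that
$$
G(r)-G(r/\Lambda)=4C_1^2\int_{r/\Lambda}^r\ell(v)\,\frac{dv}v\le C_2\,\ell(r). \tag{4.14}
$$
Let $r_k=2^{1/p}a\Lambda^k$ for $k\ge-1$, and let $t_0=0$ and $t_{k+1}=t_k+\ell(r_k)$. Then $t_k\to\infty$ and $u(0)\le r_0$.

By (4.13) and induction, $u(t)\le r_{k+1}$ for $t\in[t_k,t_{k+1}]\cap[0,T]$. By (4.14), $G(r_{k-1})\le G(r_{-1})+C_2t_k$. For such $t$ we conclude that
$$
u(t)\le\Lambda^2r_{k-1}\le\Lambda^2G^{-1}\big(G(r_0)+C_2t\big).
$$
This proves (3.1). For $\omega(r)=r$ we have $G=\log$, which gives the linear bound. The last assertion follows by letting $a\to0$. ∎

### 4.4 Proof of pathwise uniqueness

*Proof of Theorem 3.2.* We may assume $m\ge1$ in Definition 2.2, since we can always add $h_1=0$ and $\gamma_1=0$. Let $X,\bar X$ be two solutions and put $\tau=\inf\{t:X_t\ne\bar X_t\}$. Suppose that $\mathbb P[\tau<\infty]>0$.

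Cover $E$ by countably many open balls $B$ such that the closure of the concentric ball $2B$ lies in a neighbourhood $U$ as in Definition 2.2. For one of these balls and some $N$, the event
$$
\Omega_0=\{\tau<N-1,\ X_\tau^*<N,\ X_\tau\in B\}\in\mathcal F_\tau
$$
has positive probability. Let $\tau'$ be the minimum of $\tau+1$ and the first time after $\tau$ at which $X$ or $\bar X$ leaves $2B\cap\{|x|<N\}$. On $\Omega_0$ we have $X_\tau=\bar X_\tau$ and $\tau'>\tau$.

We work conditionally on $\Omega_0$, with the filtration $(\mathcal F_{\tau+t})$ and the Brownian motion $W_{\tau+t}-W_\tau$. For $i=1,\dots,m$ set
$$
Z_t^i=(X-\bar X)_{(\tau+t)\wedge\tau'},\qquad Y_t^i=h_i\big(X_{(\tau+t)\wedge\tau'}\big),\qquad\bar Y_t^i=h_i\big(\bar X_{(\tau+t)\wedge\tau'}\big).
$$
By Itô's formula and (2.3), these processes have the form required in Definition 2.1. Before $\tau'$, the coefficients of $Y^i$ are $\gamma^i=\gamma_i(\cdot,X)$ and
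$$
\beta^i=\nabla h_i\cdot b+\tfrac12\operatorname{tr}\big(\sigma\sigma^{\top}\nabla^2h_i\big),
$$
and likewise for $\bar Y^i$. After $\tau'$ all coefficients are zero.

The function $h_i$ and its first two derivatives are bounded and Lipschitz on $2B$. Hence all coefficients are bounded, and $|Y^i-\bar Y^i|$ is at most a constant times $|Z^i|$. Also, $|\beta^i-\bar\beta^i|$ is at most a constant times
$$
|b(\cdot,X)-b(\cdot,\bar X)|+|\sigma(\cdot,X)-\sigma(\cdot,\bar X)|+|Z^i|.
$$
Since $X=\bar X$ on $[0,\tau]$, we have $(X-\bar X)_{\tau+t}^*=Z_t^{i,*}$ for $\tau+t\le\tau'$. Thus (2.4) implies (2.1), with $H^i=0$ and all $k_{ij}$ equal to one constant.

Theorem 3.1, with $p=\frac12$ and $T=1$, shows that $X=\bar X$ on $[\tau,\tau']$ almost surely on $\Omega_0$. This contradicts the definition of $\tau$. ∎

### 4.5 Proof of sharpness

*Proof of Theorem 3.3.* a) For $y\in(0,1)$ let
$$
dY=2\sqrt Y\,dW^1,\qquad dU=2\sqrt Y\,dW^2,\qquad(Y_0,U_0)=(y,0),
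$$
and stop both processes when $Y$ reaches $1$. Take $Z=(Y,U)$ and $\bar Y=0$, and let $\gamma=\bar\gamma=(2,0)$ until the stopping time. Then $|g|=\sqrt2\,\pi$. So $\mathcal A_{\rm root}$ holds with $H=0$, $\omega(r)=r$ and a constant $K$ that does not depend on $y$. Moreover $|Z_0|=y$.

Let $(Y',U')$ be the unstopped solution starting at $(1,0)$. By scaling, $U_1/y$ has the law of $U'_{\tau_y}$, where $\tau_y$ is the minimum of $1/y$ and the time at which $Y'$ reaches $1/y$. We have $\tau_y\to\infty$ as $y\to0$.

The process $(Y',U')$ is a time change of a planar Brownian motion run until it hits the vertical axis. So $U'_\infty$ has a Cauchy distribution. By Fatou's lemma, $\mathbb E|U_1|/y\to\infty$ as $y\to0$.

b) Equation (3.3) satisfies (2.3) with $h(y,u)=y$, $\theta=\frac12$ and $\gamma=0$. It also satisfies (2.4) with the factor $|\gamma|$ removed.

Let $B$ be a real Brownian motion starting at $0$, and put
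$$
S(v)=\Big(2\int_0^v|B_s|\,ds\Big)^{1/2},\qquad\Theta(v)=\int_0^v\frac{ds}{S(s)}.
$$
The integral $\int_0^1|B_s|\,ds$ dominates the absolute value of a non-degenerate Gaussian variable. By scaling, $\mathbb E[S(v)^{-1}]$ is therefore a finite multiple of $v^{-3/4}$. Hence $\Theta$ is finite. Also $S(v)\le v$ for large $v$, so $\Theta(\infty)=\infty$.

Set $Y_t=S(\Theta^{-1}(t))$ and $U_t=B_{\Theta^{-1}(t)}$. Then $Y_t>0$ for $t>0$, and $\Theta^{-1}(t)=\int_0^tY_s\,ds$. In the time-changed filtration, $U$ is a local martingale with $d\langle U\rangle=Y\,dt$. Thus $W=\int Y^{-1/2}dU$ is a Brownian motion and $dU=\sqrt Y\,dW$. Finally $d(Y^2)=2|U|Y\,dt$, which gives $dY=|U|\,dt$. The zero process solves (3.3) with the same $W$. ∎

## 5 Special case: Coefficients that are Lipschitz in square roots

Let $h_1,\dots,h_m\in C^{2,1}(\mathbb R^d)$ be non-negative on $E$. We call a function on $E$ *root-Lipschitz* if it is a locally Lipschitz function of
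$$
\big(x,\sqrt{h_1(x)},\dots,\sqrt{h_m(x)}\big).
$$
For coefficients without memory, our results give the following counterpart of Itô's uniqueness theorem.

**Corollary 5.1.** *Let $b$ and $\sigma$ be root-Lipschitz. Assume that $\sigma^{\top}\nabla h_i=\sqrt{h_i}\,\gamma_i$, where $\gamma_i$ is root-Lipschitz and has no zero on $E\cap\{h_i=0\}$.*

a) *Pathwise uniqueness holds for $dX=b(X)\,dt+\sigma(X)\,dW$ in $E$. It suffices that the assumptions hold near each point of $E$, with functions $h_i$ that may depend on the point.*

b) *Let $E$ be compact, $p\in(0,1)$ and $T>0$. Then there is a constant $C'$ such that solutions starting at $x$ and $\bar x$ satisfy*
$$
\Big\|\sup_{t\le T}|X_t-\bar X_t|\Big\|_p\le C'|x-\bar x|.
$$

*Proof.* Near each point of $E$ we have $|\gamma_i|+\sqrt{h_i}\ge c$ for some $c>0$. Therefore
$$
c\,\big|\sqrt{h_i(x)}-\sqrt{h_i(\bar x)}\big|\le|\gamma_i(x)|\,\big|\sqrt{h_i(x)}-\sqrt{h_i(\bar x)}\big|+|h_i(x)-h_i(\bar x)|.
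$$
So (2.4) holds with $\omega(r)=r$ and $\theta_i=\frac12$, and a) follows from Theorem 3.2.

If $E$ is compact, these bounds hold on all of $E$. The computation in Section 4.4 then verifies $\mathcal A_{\rm root}$ for $Z^i=X-\bar X$ without any stopping. Theorem 3.1 gives b). ∎

A non-negative definite covariance with bounded second derivatives on all of $\mathbb R^d$ has a Lipschitz square root [20, Section 5.2]. This fails at a boundary where the covariance vanishes to first order. Uniqueness nevertheless persists.

**Corollary 5.2.** *Let $h$ and the symmetric matrix function $\Sigma$ be smooth on $\mathbb R^d$, and let $E=\{h\ge0\}$. Assume that $\Sigma$ is positive definite on $\{h>0\}$, and that on $\{h=0\}$*

- *$\nabla h\ne0$ and $\Sigma\nabla h=0$,*
- *the dimension of $\ker\Sigma$ is locally constant,*
- *the derivative of $\Sigma$ in the direction $\nabla h$ is positive definite on $\ker\Sigma$.*

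*Then $dX=b(X)\,dt+\Sigma(X)^{1/2}dW$ is pathwise unique in $E$ for every locally Lipschitz $b$.*

*Proof.* At interior points $\Sigma^{1/2}$ is smooth. Near a boundary point $z$, let $P$ be the spectral projection of $\Sigma$ onto the eigenvalues close to $0$. It is smooth, and on $\{h=0\}$ it projects onto $\ker\Sigma$.

Thus $\Sigma P=P\Sigma P$ vanishes on $\{h=0\}$. It follows that $\Sigma P=h\Sigma_1$ for a smooth symmetric $\Sigma_1=P\Sigma_1P$. Differentiating at $z$ in the direction $\nabla h$ shows that $\Sigma_1(z)$ is positive definite on the range of $P(z)$. Consequently
$$
\Sigma^{1/2}=\sqrt h\,S_1+S_0,\qquad S_1=(\Sigma_1+I-P)^{1/2}P,\qquad S_0=\big(\Sigma(I-P)+P\big)^{1/2}(I-P),
$$
with $S_0$ and $S_1$ smooth near $z$.

On $\{h=0\}$ we have $P\nabla h=\nabla h$. So $S_0\nabla h=hv$ for a smooth $v$, and $S_1\nabla h\ne0$ near $z$. Corollary 5.1 a) applies with $\gamma=S_1\nabla h+\sqrt h\,v$. ∎

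## 6 Application: Degenerate diffusions

### 6.1 The ball and smooth domains

**Corollary 6.1.** *Let $h\in C^{2,1}(\mathbb R^d)$, and let $b,\sigma_0,\sigma_1$ be locally Lipschitz on $E=\{h\ge0\}$. Assume that $\sigma_0^{\top}\nabla h=0$ on $E$ and that $\sigma_1^{\top}\nabla h\ne0$ on $\{h=0\}$. If $W$ and $\tilde W$ are independent, then pathwise uniqueness holds in $E$ for*
$$
dX=b(X)\,dt+\sqrt{h(X)}\,\sigma_1(X)\,dW+\sigma_0(X)\,d\tilde W.
$$
*If $E$ is compact, the estimate of Corollary 5.1 b) holds as well.*

*Proof.* Apply Corollary 5.1 with $\gamma=(\sigma_1^{\top}\nabla h,\,0)$. ∎

The choice $h(x)=1-|x|^2$, $\sigma_1=\sqrt2\,I$, $\sigma_0=0$ proves Theorem 1.1 a). The term $\sigma_0$ accommodates the random rotations considered in [13].

### 6.2 Population models

**Corollary 6.2.** *Let $I$ be finite or countable, and consider non-negative solutions of*
$$
dX^i=b_i(X)\,dt+\sqrt{X^i}\,\gamma_i(X)\cdot dW,\qquad i\in I.
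$$
*Assume that for each $N$ there are $p\in(0,1)$ and $k_{ij}\ge0$ with $\sup_i\sum_jk_{ij}^p<\infty$ such that the following holds. On $[0,N]^I$ the functions $b_i,\gamma_i$ are bounded uniformly in $i$, and*
$$
|b_i(x)-b_i(\bar x)|+|\gamma_i(x)-\gamma_i(\bar x)|\le\sum_jk_{ij}|x_j-\bar x_j|.
$$
*Then pathwise uniqueness holds among solutions with $\sup_{t\le T}\sup_iX_t^i<\infty$ almost surely for all $T$.*

*Proof.* Restrict to the event that all initial coordinates are at most $N$. Stop two solutions at the first time some coordinate of either exceeds $N$. Take $Y^i=X^i$, $\bar Y^i=\bar X^i$ and $Z^i=X^i-\bar X^i$. By (4.4), the noise coefficient of $Z^i$ satisfies
$$
|g^i|\le\pi^i+\sqrt N\,|\gamma_i(X)-\gamma_i(\bar X)|.
$$
So $\mathcal A_{\rm root}$ holds with $\omega(r)=r$ and $H^i=0$, after multiplying the $k_{ij}$ by a constant and increasing the diagonal entries. Apply Theorem 3.1 and let $N\to\infty$. ∎

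For finite $I$, the assumption just says that $b_i$ and $\gamma_i$ are locally Lipschitz. The noises may be correlated and $\gamma_i$ may vanish. Taking for $\gamma_i$ the $i$-th unit vector multiplied by $\sqrt{2g_i}$ proves Theorem 1.1 b). For $I=\mathbb Z^d$, the corollary covers populations of finite total mass with uniformly Lipschitz interactions of finite range.

**Example 6.3 (Wright–Fisher diffusions).** On the simplex $\{x\in[0,1]^d:\sum_ix_i=1\}$ consider
$$
dX^i=b_i(X)\,dt+\sum_{j\ne i}g_{ij}(X)\sqrt{X^iX^j}\,dW^{ij}.
$$
Here the $W^{ij}$, $i<j$, are independent, and $W^{ji}=-W^{ij}$. The functions $b_i$ and $g_{ij}=g_{ji}>0$ are Lipschitz. With $h_i(x)=x_i$, the vector $\gamma_i$ has the non-trivial entries $\pm g_{ij}\sqrt{x_j}$, $j\ne i$. These do not all vanish when $x_i=0$. Both parts of Corollary 5.1 apply.

**Example 6.4 (Catalytic branching networks).** Let $C_i\subset\{1,\dots,d\}$, and put $c_i(x)=\sum_{j\in C_i}x_j$, with $c_i=1$ if $C_i$ is empty. Consider
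$$
dX^i=b_i(X)\,dt+\sqrt{g_i(X)\,c_i(X)\,X^i}\,dW^i
$$
with locally Lipschitz $b_i$ and $g_i>0$. As in [7], the state space is
$$
E=\{x\in[0,\infty)^d:x_i+c_i(x)>0\text{ for all }i\}.
$$
Take $h_i(x)=x_i$. The function $\sqrt{g_ic_i}$ is root-Lipschitz, and it is positive on $E\cap\{x_i=0\}$. Corollary 5.1 a) gives pathwise uniqueness in $E$. This includes mutually and cyclically catalytic systems.

**Example 6.5 (Equations with memory).** On $[0,\infty)^d$ consider
$$
dX_t^i=b_i(t,X)\,dt+(X_t^i)^{\theta_i}\gamma_i(t,X)\cdot dW_t,\qquad\theta_i\in[\tfrac12,1].
$$
Let $b_i$ and $\gamma_i$ be bounded and Lipschitz in the supremum norm on bounded sets of times and paths. They may, for instance, depend on running maxima or on delayed values. By (4.4), Assumption $\mathcal A_{\rm SDE}$ holds with $h_i(x)=x_i$. So the equation is pathwise unique.

### 6.3 Wishart processes

Let $n\ge2$, let $W$ be an $n\times n$ matrix of independent Brownian motions, and consider positive semidefinite solutions of
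$$
dX=(B+\Gamma X+X\Gamma^{\top})\,dt+\sqrt X\,dW\,Q+Q^{\top}dW^{\top}\sqrt X. \tag{6.1}
$$
Here $B$ is symmetric and $Q$ is invertible. If $B-(n-1)Q^{\top}Q$ is positive semidefinite, then (6.1) has a weak solution for every positive semidefinite initial value [6].

**Corollary 6.6.** *Assume that $B-(n-1)Q^{\top}Q$ is positive semidefinite and that $X_0$ has rank at least $n-1$. Then (6.1) is pathwise unique and has a unique strong solution.*

The case $Q=I$, $\Gamma=0$, $B=\delta I$ is Theorem 1.1 c).

*Proof.* Let $E$ be the set of positive semidefinite matrices of rank at least $n-1$.

**Step 1: Every solution stays in $E$.** We use McKean's argument, as in [4] and [15]. The matrix $\tilde X=Q^{-\top}XQ^{-1}$ has the same rank as $X$, and its covariations are those of (1.3). Its drift is $\tilde B+\tilde\Gamma\tilde X+\tilde X\tilde\Gamma^{\top}$, where $\tilde B-(n-1)I$ is positive semidefinite.

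Let $e_k$ be the $k$-th elementary symmetric polynomial of the eigenvalues $\lambda_1,\dots,\lambda_n$ of $\tilde X$, with $e_0=1$ and $e_{-1}=0$. An upper index marks omitted eigenvalues. Then
$$
\lambda_ie_{k-1}^{(i)}\le e_k,\qquad\sum_ie_{k-1}^{(i)}=(n-k+1)e_{k-1}. \tag{6.2}
$$

By orthogonal invariance, we may evaluate Itô's formula for $e_k$ at a diagonal matrix. There the gradient of $e_k$ is $\operatorname{diag}(e_{k-1}^{(i)})$, and the quadratic term of $e_k(\tilde X+\Xi)$ is
$$
\sum_{i<j}e_{k-2}^{(i,j)}\big(\Xi_{ii}\Xi_{jj}-\Xi_{ij}^2\big).
$$
For $i\ne j$ we have $d\langle\tilde X_{ii},\tilde X_{jj}\rangle=0$ and $d\langle\tilde X_{ij}\rangle=(\lambda_i+\lambda_j)\,dt$. The second-order drift of $e_k$ is therefore
$$
-\sum_{i<j}(\lambda_i+\lambda_j)e_{k-2}^{(i,j)}=-(k-1)\sum_ie_{k-1}^{(i)}.
$$
By (6.2), the first-order drift is at least $(n-1)\sum_ie_{k-1}^{(i)}-c\,e_k$, where $c$ depends only on $n$ and $\tilde\Gamma$. Moreover $d\langle e_k\rangle=4q_k\,dt$, with $q_k=\sum_i\lambda_i(e_{k-1}^{(i)})^2$. Hence, until $e_k$ hits zero, the drift of $\log e_k$ is at least
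$$
(n-k)(n-k+1)\frac{e_{k-1}}{e_k}-\frac{2q_k}{e_k^2}-c. \tag{6.3}
$$

Suppose that (6.3) is pathwise bounded below on bounded time intervals. Then $e_k$ cannot hit zero. Otherwise a continuous local martingale would tend to $-\infty$ at the hitting time, which is impossible.

For $k=n-2\ge1$, (6.2) gives $q_k\le3e_ke_{k-1}$. So (6.3) is at least $-c$, and $e_{n-2}$ stays positive. For $n=2$ this is trivial.

For $k=n-1$ we use
$$
q_{n-1}=e_{n-1}e_{n-2}+3e_ne_{n-3},\qquad e_ne_{n-2}\le e_{n-1}^2. \tag{6.4}
$$
To verify this, let all $\lambda_i$ be positive and put $\nu_i=1/\lambda_i$. After division by $e_n^2$, the two relations become
$$
\sum_i\nu_i\Big(\sum_{j\ne i}\nu_j\Big)^2=e_1(\nu)e_2(\nu)+3e_3(\nu),\qquad e_2(\nu)\le e_1(\nu)^2.
$$
Both follow by expanding, and the general case follows by continuity.

By (6.4), expression (6.3) with $k=n-1$ is at least $-6e_{n-3}/e_{n-2}-c$. This is locally bounded because $e_{n-2}$ stays positive. Thus $e_{n-1}$ stays positive, which means that $X$ stays in $E$.

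**Step 2: Uniqueness in $E$.** Near an invertible matrix the coefficients are smooth. Near a matrix of rank $n-1$, the smallest eigenvalue $h(X)$ is simple. So $h$ and its spectral projection $P(X)$ are smooth, $\nabla h=P$, and
$$
\sqrt X=\sqrt h\,P+\big(X(I-P)+P\big)^{1/2}(I-P).
$$
The last term is smooth, so the diffusion coefficient is root-Lipschitz. The noise term of $h(X)$ is
$$
\operatorname{tr}\Big(P\big(\sqrt X\,dW\,Q+Q^{\top}dW^{\top}\sqrt X\big)\Big)=2\sqrt h\,\operatorname{tr}(QP\,dW).
$$
Hence $\gamma=2PQ^{\top}$, which is smooth and non-zero. Corollary 5.1 a) gives pathwise uniqueness. Weak existence and the Yamada–Watanabe theorem give the strong solution. ∎

## References

[1] S. R. Athreya, M. T. Barlow, R. F. Bass and E. A. Perkins. Degenerate stochastic differential equations and super-Markov chains. *Probab. Theory Related Fields* 123, 2002.

[2] R. F. Bass and E. A. Perkins. Degenerate stochastic differential equations with Hölder continuous coefficients and super-Markov chains. *Trans. Amer. Math. Soc.* 355, 2003.

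[3] R. F. Bass and E. A. Perkins. Countable systems of degenerate stochastic differential equations with applications to super-Markov chains. *Electron. J. Probab.* 9, 2004.

[4] M.-F. Bru. Wishart processes. *J. Theoret. Probab.* 4, 1991.

[5] D. L. Burkholder. Distribution function inequalities for martingales. *Ann. Probab.* 1, 1973.

[6] C. Cuchiero, D. Filipović, E. Mayerhofer and J. Teichmann. Affine processes on positive semidefinite matrices. *Ann. Appl. Probab.* 21, 2011.

[7] D. A. Dawson and E. A. Perkins. On the uniqueness problem for catalytic branching networks and other singular diffusions. *Illinois J. Math.* 50, 2006.

[8] D. DeBlassie. Uniqueness for diffusions degenerating at the boundary of a smooth bounded set. *Ann. Probab.* 32, 2004.

[9] C. L. Epstein and R. Mazzeo. *Degenerate Diffusion Operators Arising in Population Biology.* Princeton University Press, 2013.

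[10] S. Geiss. Sharp convex generalizations of stochastic Gronwall inequalities. arXiv preprint, 2021. Numbering refers to the version of April 2023.

[11] P. Graczyk and J. Małecki. Multidimensional Yamada–Watanabe theorem and its applications to particle systems. *J. Math. Phys.* 54, 2013.

[12] H. He. Strong uniqueness for a class of singular SDEs for catalytic branching diffusions. *Statist. Probab. Lett.* 79, 2009.

[13] M. Larsson and S. Pulido. Polynomial diffusions on compact quadric sets. *Stochastic Process. Appl.* 127, 2017.

[14] É. Lenglart. Relation de domination entre deux processus. *Ann. Inst. H. Poincaré Sect. B* 13, 1977.

[15] E. Mayerhofer, O. Pfaffel and R. Stelzer. On strong solutions for positive definite jump diffusions. *Stochastic Process. Appl.* 121, 2011.

[16] S. Mehri and M. Scheutzow. A stochastic Gronwall lemma and well-posedness of path-dependent SDEs driven by martingale noise. *ALEA Lat. Am. J. Probab. Math. Stat.* 18, 2021.

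[17] M.-K. von Renesse and M. Scheutzow. Existence and uniqueness of solutions of stochastic functional differential equations. *Random Oper. Stoch. Equ.* 18, 2010.

[18] D. Revuz and M. Yor. *Continuous Martingales and Brownian Motion.* Third edition, Springer, 1999.

[19] M. Scheutzow. A stochastic Gronwall lemma. *Infin. Dimens. Anal. Quantum Probab. Relat. Top.* 16, 2013.

[20] D. W. Stroock and S. R. S. Varadhan. *Multidimensional Diffusion Processes.* Springer, 1979.

[21] J. M. Swart. Pathwise uniqueness for a SDE with non-Lipschitz coefficients. *Stochastic Process. Appl.* 98, 2002.

[22] S. Watanabe and T. Yamada. On the uniqueness of solutions of stochastic differential equations II. *J. Math. Kyoto Univ.* 11, 1971.

[23] L. Xie and X. Zhang. Ergodicity of stochastic differential equations with jumps and singular coefficients. *Ann. Inst. Henri Poincaré Probab. Stat.* 56, 2020.

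[24] T. Yamada and S. Watanabe. On the uniqueness of solutions of stochastic differential equations. *J. Math. Kyoto Univ.* 11, 1971.
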